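\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\def\AA{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\Of{{\mathcal O}}
\def\pp{{\mathfrak p}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\sloppy
\title[Polynomial families on cones]
{Polynomial families on cones over rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective surface with isolated singularities which is rational over a number field. We prove that the integer points of the affine cone over $X$ form a finite union of polynomial families. For the equation $x_1^3+x_2^3+x_3^3+x_4^3=0$ we write down three families that give all integer solutions, and we show that two do not suffice. This answers a question of Vaserstein.
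\end{abstract}

\subjclass[2020]{Primary 11D25, 14G05; Secondary 11D72, 14J26}
\keywords{Diophantine equation, polynomial parametrization, rational surface, Fermat cubic, blow-up}
\maketitle

\section*{Introduction}

This paper is concerned with describing all integer solutions of homogeneous Diophantine equations by polynomials.

A subset of $\ZZ^n$ is called a \emph{polynomial family} if it is the image of a map $\ZZ^N\to\ZZ^n$ given by polynomials with integer coefficients. Answering a question of Skolem, Vaserstein~\cite{Va} proved that $\mathrm{SL}_2(\ZZ)$ is a polynomial family, and he deduced parametrizations for many linear and quadratic equations. Larsen and Nguyen~\cite{LN} extended his theorem to rings of integers of number fields. One family is not always enough: by~\cite{FV}, the Pythagorean triples form a union of two polynomial families, but not a single one.

The classical cubic example is Euler's equation
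\begin{equation}\label{euler}
x_1^3+x_2^3+x_3^3+x_4^3=0.
\end{equation}
Its rational solutions were found by Euler and Binet, see \cite[Section~13.7]{HW}. Choudhry~\cite{Ch} described the integer solutions by polynomials whose values have to be divided by a common factor. Such a factor is unbounded, so formulas of this kind do not give polynomial families. In \cite[Introduction]{Va} Vaserstein states as an open problem whether finitely many polynomial families cover the integer solutions of~\eqref{euler}, and he notes that a negative answer was conjectured in~\cite{PV}.

We show that the answer is positive, and that the same holds for the cone over any rational surface with isolated singularities, over any number field.

The common factor is created at those primes modulo which the parameter hits a base point of the parametrization. It is customary to split it into pieces indexed by the exceptional divisors. These pieces are among the coordinates on a universal torsor, see \cite{CTS}, \cite{Sa}, where they are tied to the other coordinates by equations. We take the pieces as free variables and recover the parameter from them by the Chinese Remainder Theorem. The modular inverses in that theorem are not polynomial functions. By homogeneity, however, they can be absorbed into further free variables, and division by the common factor then becomes an exact division of polynomials.

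Section~\ref{sec1} fixes the notation and contains two elementary lemmas. In Section~\ref{sec2} we consider a rational map on $\PP^m$ that is resolved by blowing up points. We construct finitely many charts which cover all $\pp$-adic points for all primes $\pp$, and in which the common factor is a monomial. In Section~\ref{sec3} these charts are assembled into one polynomial map.

Section~\ref{sec4} can be read independently. It treats equation~\eqref{euler} by a direct computation with Eisenstein integers and produces an explicit family with $16$ parameters.

The conclusions are collected in Section~\ref{sec5}. Theorem~\ref{tmain} is the general finiteness statement, and Corollary~\ref{csurf} applies it to surfaces. Theorem~\ref{teuler} says that the least number of families needed for~\eqref{euler} is three.

Throughout, $K$ is a number field with ring of integers $\Of$ and algebraic closure $\overline K$.

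\section{Preliminaries on polynomial families}
\label{sec1}

A \emph{polynomial family} in $\Of^{n+1}$ is the image of a map $\Of^N\to\Of^{n+1}$ given by polynomials with coefficients in $\Of$. For a closed subvariety $X\subseteq\PP^n_K$ we denote by $C_X\subseteq\AA^{n+1}_K$ the affine cone over $X$, and we put $C_X(\Of)=C_X(K)\cap\Of^{n+1}$.

Bounded denominators do no harm.

\begin{lemma}\label{lden}
Let $\Psi\colon\AA^N\to\AA^{n+1}$ be a polynomial map with coefficients in $K$, and let $D$ be a positive integer. Then $\Psi(D^{-1}\Of^N)\cap\Of^{n+1}$ is a finite union of polynomial families.
\end{lemma}

\begin{proof}
After rescaling the variables we have $D=1$. Take a positive integer $q$ such that $q\Psi$ has coefficients in $\Of$. For $a\in\Of^N$ the map $\tau\mapsto\Psi(a+q\tau)-\Psi(a)$ has coefficients in $\Of$. So our set is the union of the images of the maps $\tau\mapsto\Psi(a+q\tau)$, where $a$ runs through those representatives of $\Of^N/q\Of^N$ for which $\Psi(a)$ is integral.
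\end{proof}

For a nonzero prime ideal $\pp$ of $\Of$ let $K_\pp$ and $\Of_\pp$ be the completions. We write $|\cdot|_\pp$ for the absolute value on an algebraic closure of $K_\pp$, and $\|\cdot\|_\pp$ for the maximum norm of a vector. An \emph{adelic constant} is a collection $c=(c_\pp)$ of positive real numbers with $c_\pp=1$ for almost all $\pp$.

All embeddings of fields are taken over $K$. If $H$ is a tuple of polynomials over a finite extension $L$ of $K$ and $\sigma$ is an embedding of $L$, then $H^\sigma$ is obtained by applying $\sigma$ to the coefficients. A closed point $p$ of $\AA^m_L$ with residue field $L(p)$ is regarded as an element of $L(p)^m$.

\begin{lemma}\label{lnear}
Let $H$ be a tuple of polynomials in $L[u_1,\ldots,u_m]$ whose common zero set $Z\subset\AA^m_L$ is finite, and let $\epsilon$ be an adelic constant. Then there is an adelic constant $c$ with the following property. If $\sigma\colon L\to K_\pp$ is an embedding, $u\in\Of_\pp^m$, and $\|H^\sigma(u)\|_\pp<c_\pp$, then
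$$
\|u-\sigma'(p)\|_\pp<\epsilon_\pp
$$
for some $p\in Z$ and some extension $\sigma'\colon L(p)\to K_\pp$ of $\sigma$.
\end{lemma}

\begin{proof}
Fix $\pp$ and one of the finitely many $\sigma$. The points $\sigma'(p)$ are exactly the zeros of $H^\sigma$ in $K_\pp^m$. The points of $\Of_\pp^m$ at distance at least $\epsilon_\pp$ from all of them form a compact set, on which $\|H^\sigma\|_\pp$ has a positive lower bound. It remains to check that $c_\pp=1$ works for almost all $\pp$.

Choose monic separable polynomials $P_i\in L[T]$ such that $P_i(u_i)$ vanishes on $Z$. By the Nullstellensatz, a power of $P_i(u_i)$ lies in the ideal generated by $H$. Hence for almost all $\pp$ the inequality $\|H^\sigma(u)\|_\pp<1$ implies $|P_i^\sigma(u_i)|_\pp<1$ for all $i$. For almost all $\pp$ Hensel's Lemma then gives $z\in\Of_\pp^m$ with $z\equiv u\pmod\pp$ and $P_i^\sigma(z_i)=0$. In particular, $\|H^\sigma(z)\|_\pp<1$.

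The equations $P_i(u_i)=0$ define a finite set. At each of its points outside $Z$ the vector $H$ is nonzero, and so it has norm $1$ at almost all primes. After discarding finitely many more primes we conclude that $z$ is a zero of $H^\sigma$.
\end{proof}

\section{Blow-ups and monomial charts}
\label{sec2}

We say that a variety $Y$ is a \emph{tower over} $\PP^m_K$ if it is obtained from $\PP^m_K$ by a finite sequence of blow-ups of closed points. Infinitely near points are allowed.

In this section and the next one we fix a tower $\pi\colon Y\to\PP^m_K$ with $m\ge1$, a closed subvariety $X\subseteq\PP^n_K$, and a morphism $\varphi\colon Y\to X$. The rational map $\varphi\circ\pi^{-1}$ is given by a tuple $F=(F_0,\ldots,F_n)$ of forms of some degree $d$ without a common factor. Their common zeros in $\PP^m$ are the points of indeterminacy, and there are finitely many of them.

Let $f$ be a rational map from a smooth variety over $\overline K$ to $\PP^n$. We say that $f$ has \emph{depth} $0$ at a point $q$ if it is regular at $q$. It has depth at most $h+1$ if, after blowing up $q$, it has finitely many points of indeterminacy on the exceptional divisor, each of depth at most $h$.

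A map that is resolved by blowing up points has finite depth everywhere. Indeed, a point of indeterminacy must be blown up at some stage. Blow-ups of distinct points commute, so we may blow it up first and use induction on the number of blow-ups. In particular, this applies to $F$.

\begin{definition}
A \emph{monomial chart} is a triple $(L,\psi,\mu)$, where $L$ is a finite extension of $K$, $\psi$ is an $(m+1)$-tuple of polynomials in $L[u_1,\ldots,u_m]$, and $\mu$ is a monomial in $u_1,\ldots,u_m$ with coefficient $1$, such that
$$
F(\psi)=\mu\, G
$$
for a tuple of polynomials $G$. We call $G$ the \emph{cofactor} of the chart.
\end{definition}

\begin{lemma}\label{llocal}
Let $m\ge2$, and let $(L,\psi,\mu)$ be a monomial chart with cofactor $G$. Assume that $G$ has no zeros in a punctured Zariski neighbourhood of the origin, and that the rational map given by $G$ has finite depth at the origin. Then there are a finite set $\mathcal A$ of monomial charts and adelic constants $\epsilon,c$ with the following property. For every $\sigma\colon L\to K_\pp$ and every $u\in K_\pp^m$ with $\|u\|_\pp<\epsilon_\pp$ one can find a chart $(L',\psi',\mu')\in\mathcal A$ with cofactor $G'$, an embedding $\sigma'\colon L'\to K_\pp$, and a point $u'\in\Of_\pp^m$ such that
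$$
\psi^\sigma(u)=(\psi')^{\sigma'}(u')
\qquad\text{and}\qquad
\|(G')^{\sigma'}(u')\|_\pp\ge c_\pp .
$$
\end{lemma}

\begin{proof}
We use induction on the depth, and we always take $\epsilon_\pp\le1$. Near the origin the components of $G$ have no common divisor. So if the depth is $0$, then $G(0)\ne0$, and the given chart alone has the required property.

Let the depth be positive, and let $a$ be the least order of vanishing at the origin of a component of $G$. Consider the standard charts of the blow-up of the origin,
$$
\beta_i(u)=(u_iu_1,\ldots,u_iu_{i-1},\,u_i,\,u_iu_{i+1},\ldots,u_iu_m),
\qquad i=1,\ldots,m.
$$
We have $G\circ\beta_i=u_i^aG_i$. Put $\mu_i=u_i^a\cdot(\mu\circ\beta_i)$. Then $(L,\psi\circ\beta_i,\mu_i)$ is a monomial chart with cofactor $G_i$.

In a neighbourhood of the hyperplane $u_i=0$ the tuple $G_i$ vanishes only on this hyperplane, and it does not vanish on it identically. Thus its zeros there have codimension at least two and are points of indeterminacy. They form a finite set $Z_i$, and the depth at each of them is smaller.

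For $p\in Z_i$ write $\mu_i(p+u)=\mu_{i,p}(u)\,g(u)$, where $\mu_{i,p}$ is a monomial and $g(0)\ne0$. Then
$$
\bigl(L(p),\ \psi(\beta_i(p+u)),\ \mu_{i,p}\bigr)
$$
is a monomial chart with cofactor $g(u)G_i(p+u)$, and the inductive hypothesis applies to it. Let $\epsilon'$ and $c'$ be adelic constants that serve for all pairs $(i,p)$. Let $\mathcal A$ consist of all the charts obtained in this way, together with the $m$ charts $(L,\psi\circ\beta_i,\mu_i)$. Apply Lemma~\ref{lnear} to $\epsilon'$ and to each of the tuples $(u_i,G_i)$, and let $c''$ be the minimum of the resulting constants. We put $\epsilon=\min(1,c'')$ and $c=\min(c',c'')$.

Now let $\|u\|_\pp<\epsilon_\pp$. Choosing $i$ with $|u_i|_\pp$ maximal, we get $u=\beta_i(\tilde u)$, where $\tilde u\in\Of_\pp^m$ and $|\tilde u_i|_\pp<c''_\pp$. If $\|G_i^\sigma(\tilde u)\|_\pp\ge c''_\pp$, we use the chart $(L,\psi\circ\beta_i,\mu_i)$. Otherwise $\|\tilde u-\sigma'(p)\|_\pp<\epsilon'_\pp$ for some $p\in Z_i$ and some $\sigma'$ extending $\sigma$, and we apply the inductive hypothesis to the point $\tilde u-\sigma'(p)$.
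\end{proof}

\begin{proposition}\label{patlas}
There are monomial charts $(L_j,\psi_j,\mu_j)$, $j=1,\ldots,J$, and an adelic constant $c$ with the following property. For every $\pp$ and every nonzero $x\in K_\pp^{m+1}$ there exist an index $j$, an embedding $\sigma\colon L_j\to K_\pp$, a point $u\in\Of_\pp^m$, and a scalar $\rho\in K_\pp$ such that
\begin{equation}\label{eatlas}
x=\rho\,\psi_j^\sigma(u),\qquad
|\rho|_\pp=\|x\|_\pp,\qquad
\|F(x)\|_\pp\ge c_\pp\,\|x\|_\pp^d\,|\mu_j(u)|_\pp .
\end{equation}
\end{proposition}

\begin{proof}
Let $\iota_i\colon\AA^m\to\AA^{m+1}$, $i=0,\ldots,m$, be the map that inserts $1$ in the $i$-th place. Dividing $x$ by a coordinate $\rho=x_i$ of maximal absolute value, we may assume that $x=\iota_i(u)$ with $u\in\Of_\pp^m$.

The tuple $F\circ\iota_i$ has finitely many zeros $p$, and it has none if $m=1$. Lemma~\ref{llocal} applies to each of the charts $(L(p),\iota_i(p+u),1)$ with $L=K$. It provides finitely many charts that serve for all points $u$ at distance less than $\epsilon_\pp$ from a zero of $F\circ\iota_i$ in $K_\pp^m$, where $\epsilon$ is an adelic constant. By Lemma~\ref{lnear}, at all other points $\|F(\iota_i(u))\|_\pp$ is bounded below by an adelic constant. For these points we use the chart $(K,\iota_i,1)$.
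\end{proof}

\section{Gluing the charts}
\label{sec3}

We keep the charts from Proposition~\ref{patlas} and introduce parameters
$$
e_j,\,w_j\in L_j^m,\quad \lambda_j\in L_j\quad(j=1,\ldots,J),
\qquad z\in K^{m+1},\qquad t\in K.
$$
A choice of $K$-bases in the fields $L_j$ identifies the set of parameters with $\AA^N(K)$ for some $N$. Let $\sigma$ run through the embeddings $L_j\to\overline K$. Then the entries of all $\sigma e_j$, $\sigma w_j$, $\sigma\lambda_j$, together with $z$ and $t$, form a system of linear coordinates on $\AA^N$ over $\overline K$. Put
$$
M_{j,\sigma}=\mu_j(\sigma e_j),\qquad M=\prod_{j,\sigma}M_{j,\sigma},
$$
and
\begin{equation}\label{exi}
\xi=Mz+\sum_{j,\sigma}\frac{M}{M_{j,\sigma}}\,(\sigma\lambda_j)\,
\psi_j^\sigma(\sigma e_j\cdot\sigma w_j),
\end{equation}
where the dot denotes the coordinatewise product. The Galois group of $K$ permutes the factors of $M$ and the terms of the sum. So $M$ and the components of $\xi$ are polynomials on $\AA^N$ with coefficients in $K$.

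\begin{lemma}\label{ldiv}
The formula $\Psi=t\,F(\xi)/M$ defines a polynomial map $\AA^N\to C_X$ over $K$.
\end{lemma}

\begin{proof}
Fix a pair $(j,\sigma)$. All terms of~\eqref{exi} other than the one with this index are divisible by $M_{j,\sigma}$. Hence $\xi\equiv s\,\psi_j^\sigma(\sigma e_j\cdot\sigma w_j)$ modulo $M_{j,\sigma}$ for some polynomial $s$. Let $G_j$ be the cofactor of the $j$-th chart. Since $F$ is homogeneous and $\mu_j$ is a monomial,
$$
F(\xi)\equiv s^d\,\mu_j(\sigma e_j)\,\mu_j(\sigma w_j)\,
G_j^\sigma(\sigma e_j\cdot\sigma w_j)\equiv0 \pmod{M_{j,\sigma}}.
$$
The monomials $M_{j,\sigma}$ involve disjoint sets of coordinates, so their product divides $F(\xi)$. The map $\Psi$ takes values in $C_X$ on the dense set $M\ne0$, and therefore everywhere.
\end{proof}

\begin{proposition}\label{pcover}
There is a positive integer $D$ such that $\Psi(D^{-1}\Of^N)$ contains every vector $y\in\Of^{n+1}$ of the form $y=t_0F(x)$ with $t_0\in K$ and $x\in K^{m+1}$.
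\end{proposition}

\begin{proof}
We may assume that $y\ne0$. For quantities depending on $\pp$ and $y$ we write $A\ll B$ if $A\le C_\pp B$ for all $\pp$, with an adelic constant $C$ that does not depend on $y$. We write $A\asymp B$ if $A\ll B\ll A$. For each $\pp$ we fix an embedding of $\overline K$ into the algebraic closure of $K_\pp$. It suffices to represent $y$ by parameters all of whose conjugates have absolute value $\ll1$, because such parameters lie in $D^{-1}\Of^N$ for some fixed $D$.

The class group of $K$ is finite, so after rescaling $x$ we have $\|x\|_\pp\asymp1$. Let $S$ be the finite set of primes with $\|F(x)\|_\pp<1$. For $\pp\in S$ choose $j(\pp)$, $\sigma_\pp$, $u_\pp$, $\rho_\pp$ as in~\eqref{eatlas}, and call the pair $(j(\pp),\sigma_\pp)$ \emph{distinguished} at $\pp$. At primes outside $S$ no pair is distinguished. We have $\mu_{j(\pp)}(u_\pp)\ne0$, since $F(x)\ne0$.

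The embedding $\sigma_\pp$ defines a prime $\tilde\pp$ of $L_{j(\pp)}$ with completion $K_\pp$. As the local degree is one, no other embedding defines the same prime.

\smallskip
\emph{Choice of $e_j$.} If the variable $u_i$ does not occur in $\mu_j$, we put $e_{j,i}=1$. Otherwise we take for $e_{j,i}$ a generator of a principal ideal
$$
\mathfrak b\prod_{\pp\in S,\ j(\pp)=j}\tilde\pp^{\,\ord_\pp(u_{\pp,i})},
$$
where $\mathfrak b$ belongs to a fixed finite set of representatives of the ideal classes of $L_j$. Then $|\sigma e_{j,i}|_\pp\asymp|u_{\pp,i}|_\pp$ if $(j,\sigma)$ is distinguished at $\pp$ and $u_i$ occurs in $\mu_j$. In all other cases $|\sigma e_{j,i}|_\pp\asymp1$.

Consequently, $|M_{j,\sigma}|_\pp\asymp1$ for every pair that is not distinguished at $\pp$. Moreover, $|M|_\pp\asymp|\mu_{j(\pp)}(u_\pp)|_\pp$ for $\pp\in S$, and $|M|_\pp\asymp1$ for $\pp\notin S$. By~\eqref{eatlas} and the definition of $S$,
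\begin{equation}\label{eM}
|M|_\pp\ll\|F(x)\|_\pp .
\end{equation}
For $\pp\in S$ the element $Q_\pp=M/M_{j(\pp),\sigma_\pp}$ lies in $K_\pp$ and satisfies $|Q_\pp|_\pp\asymp1$.

\smallskip
\emph{Choice of $w_j$ and $\lambda_j$.} For $\pp\in S$ and $j=j(\pp)$, the elements
$$
u_{\pp,i}/\sigma_\pp e_{j,i}\qquad\text{and}\qquad\rho_\pp/Q_\pp
$$
of $K_\pp$ have absolute value $\ll1$. Hence they lie in the completion at $\tilde\pp$ of a fractional ideal $\mathfrak a_j$ of $L_j$ that does not depend on $y$. By the Chinese Remainder Theorem there are $w_{j,i},\lambda_j\in\mathfrak a_j$ such that $\sigma_\pp w_{j,i}$ and $\sigma_\pp\lambda_j$ are arbitrarily close to these elements, for all such $\pp$ at once. The distinguished term of~\eqref{exi} is then close to $\rho_\pp\psi_j^{\sigma_\pp}(u_\pp)=x$. We make the norm of the difference at most $|M|_\pp$.

\smallskip
\emph{Choice of $z$ and $t$.} Define $z\in K^{m+1}$ by the condition $\xi=x$. Every term of the sum in~\eqref{exi} that is not distinguished at $\pp$ has norm $\ll|M|_\pp$. For $\pp\notin S$ we also have $\|x\|_\pp\ll|M|_\pp$. Together with the previous step this gives $\|z\|_\pp\ll1$ for all $\pp$.

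Finally, put $t=t_0M$. Then $\Psi$ takes the value $y$, and~\eqref{eM} yields
$$
|t|_\pp=\frac{\|y\|_\pp\,|M|_\pp}{\|F(x)\|_\pp}\ll1. \qedhere
$$
\end{proof}

\section{The Fermat cubic surface}
\label{sec4}

Here $K=\QQ$, and the notation of the previous two sections is not used. Let $\omega$ be a primitive cube root of unity, $R=\ZZ[\omega]$, and $\theta=\omega-\omega^2$, so that $\theta^2=-3$. We write $\Tr\alpha=\alpha+\bar\alpha$ and $\Nm(\alpha)=\alpha\bar\alpha$. Note that $\alpha\equiv\bar\alpha\pmod\theta$, and that the elements of trace zero are the integer multiples of $\theta$.

The substitution
\begin{equation}\label{esub}
\alpha=\omega x_1+\omega^2x_2,\qquad \beta=-\omega x_3-\omega^2x_4
\end{equation}
identifies $\ZZ^4$ with $R^2$ and turns~\eqref{euler} into $\Tr(\alpha)\Nm(\alpha)=\Tr(\beta)\Nm(\beta)$. If $\alpha=\delta u$ and $\beta=\delta v$, the equation becomes
\begin{equation}\label{etr}
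\Nm(\delta)\Tr(\delta\eta)=0,\qquad\text{where}\quad \eta=u^2\bar u-v^2\bar v .
\end{equation}
So for $\eta\ne0$ the element $\delta$ is a rational multiple of $\bar\eta/\theta$. This is the solution of Euler and Binet. To control integrality we need the rational integers that divide $\eta$.

\begin{lemma}\label{lprime}
Let $u,v\in R$ be coprime, let $p\ne3$ be a prime number, and suppose that $p^k\mid\eta$ with $k\ge1$. Then one of the following holds:
\begin{enumerate}
\item[(i)] $u\equiv v\pmod{p^k}$;
\item[(ii)] $p=\varpi\bar\varpi$ with $\varpi^k\mid u$ and $\bar\varpi^k\mid v$;
\item[(iii)] $p=\varpi\bar\varpi$ with $u\equiv\omega v\pmod{\varpi^k}$ and $u\equiv\omega^2v\pmod{\bar\varpi^k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $uv$ is prime to $p$, and let $\rho=u/v\in R/p^kR$. Then $\rho^2\bar\rho=\rho\bar\rho^2=1$, so $\rho=\bar\rho$ and $\rho^3=1$. Thus $\rho$ is a cube root of unity in $\ZZ/p^k\ZZ$. If $\rho=1$, we get~(i). Otherwise $p\equiv1\pmod3$, and $p=\varpi\bar\varpi$ splits. The cube roots of unity modulo $\varpi^k$ are $1,\omega,\omega^2$. After interchanging $\varpi$ and $\bar\varpi$ if necessary, $\rho\equiv\omega\pmod{\varpi^k}$. Conjugation gives $\rho\equiv\omega^2\pmod{\bar\varpi^k}$, which is~(iii).

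Now suppose that $uv$ is not prime to $p$. If a prime of $R$ over $p$ divides $v$, then it divides $u^2\bar u$ but not $u$, so its conjugate divides $u$. Hence in any case some prime $\varpi$ over $p$ divides $u$. In the same way $\varpi\nmid v$ and $\varpi\mid\bar v$. It follows that $p=\varpi\bar\varpi$ splits and that $\varpi\nmid\bar u$. Put $i=\ord_\varpi u$ and $j=\ord_\varpi\bar v$. If $i\le j$, then $\bar\eta=u\bar u^2-v\bar v^2$ has order $i$ at $\varpi$. If $j\le i$, then $\eta$ has order $j$. Hence $\min(i,j)\ge k$, which is~(ii).
\end{proof}

Take parameters $r,t\in\ZZ$ and $a,b,c,d,f,\varepsilon,\zeta\in R$, that is, $16$ integer parameters in all. Put
\begin{equation}\label{efam}
\begin{aligned}
u&=a\Nm(\varepsilon\zeta)+3r\bigl(c\,\varepsilon\Nm(\zeta)
      +\Nm(\varepsilon)(\omega d\,\bar\zeta+\omega^2f\zeta)\bigr),\\
v&=a\Nm(\varepsilon\zeta)+3r\bigl(b\,\bar\varepsilon\Nm(\zeta)
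      +\Nm(\varepsilon)(d\,\bar\zeta+f\zeta)\bigr),\\
\kappa&=\frac{u\bar u^2-v\bar v^2}{3\theta\,r\Nm(\varepsilon\zeta)},
\qquad \alpha=t\kappa u,\qquad \beta=t\kappa v .
\end{aligned}
\end{equation}
We regard these expressions as functions of $16$ indeterminates $\tau_1,\ldots,\tau_{16}$, with conjugation acting on the coefficients.

\begin{lemma}\label{lpoly}
The expression $\kappa$ belongs to $R[\tau_1,\ldots,\tau_{16}]$. Consequently, \eqref{esub} and~\eqref{efam} define a polynomial family $\mathcal E\subset\ZZ^4$ of solutions of~\eqref{euler}.
\end{lemma}

\begin{proof}
The ring $R[\tau]$ is factorial, and $\theta,r,\varepsilon,\bar\varepsilon,\zeta,\bar\zeta$ are pairwise non-associate primes in it. It suffices to check that $\eta$ is divisible by each of $3\theta r$, $\varepsilon$, $\bar\varepsilon$, $\zeta$, $\bar\zeta$.

If $u=v+qh$ and $q=\bar q$, then
\begin{equation}\label{eexp}
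\eta=q\,v\,(2s+\bar s)+q^2h\,(s+2\bar s)+q^3h^2\bar h,
\qquad\text{where}\quad s=h\bar v .
\end{equation}
Both $2s+\bar s$ and $s+2\bar s$ are divisible by $\theta$. Taking $q=3r$, we see that $3\theta r\mid\eta$.

Next, $\varepsilon$ divides $u$ and $\bar v$, while $\bar\varepsilon$ divides $\bar u$ and $v$. So both divide $\eta$.

Finally, $u\equiv\omega v\pmod\zeta$ and $u\equiv\omega^2v\pmod{\bar\zeta}$. By conjugation, $\bar u\equiv\omega\bar v\pmod\zeta$ and $\bar u\equiv\omega^2\bar v\pmod{\bar\zeta}$. Hence $u^2\bar u\equiv v^2\bar v$ modulo $\zeta$ and modulo $\bar\zeta$.

The product $\kappa\eta$ changes sign under conjugation, so~\eqref{etr} holds identically with $\delta=t\kappa$.
\end{proof}

\begin{proposition}\label{peuler}
Let $(x_1,x_2,x_3,x_4)$ be an integer solution of~\eqref{euler} with $\gcd(x_1,\ldots,x_4)=1$ and $x_1+x_3\equiv x_2+x_4\equiv0\pmod3$. Then all its integer multiples belong to $\mathcal E$.
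\end{proposition}

\begin{proof}
Because of the parameter $t$, it is enough to treat the solution itself. The congruences mean that $\alpha\equiv\beta\pmod3$.

Suppose that $\alpha=\beta$. Set $a=\varepsilon=\zeta=t=1$ and $b=d=f=0$, so that $u=1+3rc$ and $v=1$. By~\eqref{eexp}, at $r=0$ the family gives $\alpha=\beta=(2\bar c+c)/\theta$. As $c$ runs through $R$, the element $2\bar c+c$ runs through the lattice spanned by $3$ and $\omega^2-1$, which is $\theta R$. This settles the case.

From now on $\alpha\ne\beta$. Write $\alpha=\delta u$ and $\beta=\delta v$ with coprime $u,v\in R$. Then $3\nmid\delta$. Also $\eta\ne0$, since $u\Nm(u)=v\Nm(v)$ would imply $\Nm(u)=\Nm(v)$ and $u=v$. By~\eqref{etr}, the product $\delta\eta$ is a nonzero integer multiple of $\theta$. In particular, $\ord_\theta(\delta\eta)$ is odd.

We claim that $u\equiv v\pmod3$. Since $\theta^2\mid\delta(u-v)$ and $\ord_\theta\delta\le1$, we have $u=v+\theta h$ for some $h\in R$, and $v$ is prime to $\theta$. Suppose that $\theta\nmid h$. Then $\ord_\theta\delta=1$, and
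$$
\eta\equiv\theta(2hv\bar v-v^2\bar h)\equiv\theta hv^2\pmod{\theta^2}.
$$
Thus $\ord_\theta(\delta\eta)=2$. This contradiction proves the claim.

So we may write $u=v+3^lh$ with $l\ge1$ and $3\nmid h$. Let us show that
\begin{equation}\label{ethree}
\ord_\theta(\eta/3^l)\le2 .
\end{equation}
By~\eqref{eexp}, we have $\eta/3^l\equiv v(2s+\bar s)\pmod{\theta^3}$, where $s=h\bar v=s_0+s_1\omega$ with $s_0,s_1\in\ZZ$, and $3\nmid s$. Here $2s+\bar s=3s_0+s_1(\omega-1)$. If $3\nmid s_1$, this element has order $1$ at $\theta$. If $3\mid s_1$, then $3\nmid s_0$ and the order is $2$. This proves~\eqref{ethree}.

For every prime number $p\ne3$ dividing $\eta$, let $p^k$ be the largest power of $p$ that divides $\eta$, and choose one of the cases of Lemma~\ref{lprime} that holds. Let $r$ be the product of $3^{l-1}$ and the numbers $p^k$ from case~(i). Let $\varepsilon$ and $\zeta$ be the products of the elements $\varpi^k$ from cases~(ii) and~(iii), respectively. The five moduli
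$$
3r,\qquad\varepsilon,\qquad\bar\varepsilon,\qquad\zeta,\qquad\bar\zeta
$$
are pairwise coprime, and their product is $M=3r\Nm(\varepsilon\zeta)$. Modulo them the vector $(u,v)$ is a multiple of
$$
(1,1),\qquad(0,1),\qquad(1,0),\qquad(\omega,1),\qquad(\omega^2,1),
$$
respectively. By the Chinese Remainder Theorem there are $a,b,c,d,f\in R$ such that
$$
(u,v)\equiv a\frac M{3r}(1,1)+b\frac M\varepsilon(0,1)+c\frac M{\bar\varepsilon}(1,0)
+d\frac M\zeta(\omega,1)+f\frac M{\bar\zeta}(\omega^2,1)\pmod M .
$$
Changing $b$ by a multiple of $\varepsilon$ and $c$ by a multiple of $\bar\varepsilon$, we turn this congruence into an equality. It then coincides with the first two lines of~\eqref{efam}.

By Lemma~\ref{lpoly}, the element $\kappa=\bar\eta/(\theta M)$ lies in $R$. It is divisible by no prime number $p\ne3$ by the choice of $M$, and it is not divisible by $3$ by~\eqref{ethree}. Since $\delta\in R$ is a rational multiple of $\kappa$, we get $\delta=t\kappa$ with $t\in\ZZ$.
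\end{proof}

\begin{example}
The identity $1^3+12^3=9^3+10^3$ gives the solution $(1,12,-10,-9)$. Here $u=\alpha=-12-11\omega$, $v=\beta=-9+\omega$, and $\eta=-3\cdot7\cdot37\,\theta$. The primes $7$ and $37$ fall under cases~(ii) and~(iii), respectively. The proof yields $r=1$, $\varepsilon=3+\omega$, $\zeta=3+7\omega$, and $\kappa=t=1$.
\end{example}

\section{Main results}
\label{sec5}

\begin{theorem}\label{tmain}
Let $X\subseteq\PP^n_K$ be a closed subvariety. Suppose that there are a tower $Y$ over $\PP^m_K$ and a morphism $\varphi\colon Y\to X$ such that $X(K)\setminus\varphi(Y(K))$ is finite. Then $C_X(\Of)$ is a finite union of polynomial families.
\end{theorem}

\begin{proof}
The integer vectors on a line through the origin in $K^{n+1}$ form a finitely generated $\Of$-module, hence a polynomial family. So it suffices to prove the following claim for an arbitrary tower $Y$ and morphism $\varphi\colon Y\to X$: the integer vectors over $\varphi(Y(K))$ lie in a finite union of polynomial families contained in $C_X(\Of)$.

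We argue by induction on $m$. The case $m=0$ has just been treated. Let $m\ge1$ and $q\in Y(K)$. If $q$ is outside the exceptional locus of $\pi\colon Y\to\PP^m$, then $\varphi(q)$ is represented by $F(x)$ for some $x\in K^{m+1}$. The vectors over all such points are covered by Proposition~\ref{pcover} together with Lemmas~\ref{lden} and~\ref{ldiv}.

Otherwise consider the last blow-up in the tower whose centre is an image of $q$. This centre is a $K$-point, so its exceptional divisor is $\PP^{m-1}_K$. The point $q$ lies on the strict transform $E\subset Y$ of this divisor, and $E$ is a tower over $\PP^{m-1}_K$. There are finitely many such $E$, and the inductive hypothesis applies to the restriction of $\varphi$ to each of them.
\end{proof}

The hypothesis of Theorem~\ref{tmain} holds whenever $\varphi$ is birational and $X$ has isolated singularities. Indeed, a smooth $K$-point of $X$ is the centre of a valuation of $K(X)$ with residue field $K$, and the centre of this valuation on $Y$ is a $K$-point. This is the usual proof of the Lang--Nishimura Lemma. Since every rational map from $\PP^2_K$ to a projective variety is resolved by a tower, we obtain the following.

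\begin{corollary}\label{csurf}
Let $X\subseteq\PP^n_K$ be a surface with isolated singularities which is rational over $K$. Then $C_X(\Of)$ is a finite union of polynomial families.
\end{corollary}

For instance, this applies to every smooth cubic surface containing two skew lines that are defined over $K$ or conjugate over $K$. Theorem~\ref{tmain} has applications in higher dimension as well. The Segre cubic has isolated singularities and is the birational image of $\PP^3$ blown up at five points, see \cite[Section~9.4]{Do}. Hence the integer solutions of the system
$$
x_1+\ldots+x_6=x_1^3+\ldots+x_6^3=0
$$
form finitely many polynomial families.

For the Fermat cubic surface the number of families can be determined exactly.

\begin{theorem}\label{teuler}
The set of integer solutions of $x_1^3+x_2^3+x_3^3+x_4^3=0$ is the union of three polynomial families with $16$ parameters each. They are obtained from the family $\mathcal E$ given by \eqref{esub} and~\eqref{efam} by cyclic permutations of $x_1,x_2,x_3$. This set is not a union of two polynomial families.
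\end{theorem}

\begin{proof}
Let $A$ be $\ZZ$ or a polynomial ring over $\ZZ$, and consider a solution of~\eqref{euler} in $A$. The ring $A/3A$ is a domain of characteristic $3$, so $x_1+x_2+x_3+x_4\in3A$. Then $x_4^3\equiv-(x_1+x_2+x_3)^3\pmod9$. The identity
$$
(x_1+x_2+x_3)^3-x_1^3-x_2^3-x_3^3=3(x_1+x_2)(x_1+x_3)(x_2+x_3)
$$
now shows that one of the sums $x_1+x_2$, $x_1+x_3$, $x_2+x_3$ lies in $3A$.

Take $A=\ZZ$. After a cyclic permutation of $x_1,x_2,x_3$, any primitive solution satisfies the assumptions of Proposition~\ref{peuler}. This proves the first assertion.

For the second one we follow the argument used for Pythagorean triples in~\cite{FV}. A polynomial family of solutions is a solution in a polynomial ring. So one of the three sums is divisible by $3$ on the whole family. Hence a family contains at most one of the solutions $(1,0,0,-1)$, $(0,1,0,-1)$, $(0,0,1,-1)$.
\end{proof}

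\begin{remark}
The cone cannot be replaced by an affine part of $X$. The surface $U$ given by $x^3+y^3+z^3=1$ is the complement of a smooth anticanonical curve in the Fermat cubic, so it carries a nonzero logarithmic $2$-form. Logarithmic forms pull back to logarithmic forms \cite[Chapter~11]{Ii}, and $\AA^N$ has no nonzero logarithmic $2$-form. Thus every polynomial family on $U$ lies in a curve. On the other hand, the integer points are Zariski dense in $U$, see \cite{Le}, \cite{Be}. So finitely many polynomial families do not cover them.
\end{remark}

\begin{remark}
Our families contain imprimitive vectors along with primitive ones. We do not prove that the primitive solutions of~\eqref{euler} alone form a finite union of polynomial families. Nor does the method apply to cubic surfaces that are not rational over $K$.
\end{remark}

\end{document}
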